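\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\IGL}{IGL}
\DeclareMathOperator{\pos}{pos}
\newcommand{\tO}{\tilde O}
\def\DEF#1{\textbf{\emph{#1}}}

\begin{document}

\title{The Inverse Geodesic Length of Planar Graphs\\ and Graphs of Bounded Genus in $\tilde O(n^{3/2})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse geodesic length of a graph adds up the reciprocals of all its pairwise distances. We compute it deterministically in $\tO(n^{3/2})$ time for weighted planar graphs with $n$ vertices, improving Cabello's bound of $\tO(n^{9/5})$. The same running time holds for the Wiener index, where the previous bound was $\tO(n^{5/3})$, and for undirected graphs of bounded genus. The algorithm partitions the pairs of vertices into products of total size $\tO(n^{3/2})$ such that, in each product, all pairs have shortest paths through a common vertex. This size is optimal up to logarithmic factors. We also show that an algorithm with exponent $\alpha$ for either index gives algorithms with exponent $2\alpha$ for Exact Triangle and $5$-SUM.
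\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and positive edge lengths, and write $d_G(u,v)$ for the distance from $u$ to $v$. The \DEF{inverse geodesic length} of $G$ is
\[
  \IGL(G)~=~\sum_{uv\in\binom V2}\frac1{d_G(u,v)} .
\]
Unreachable pairs contribute $0$, and in directed graphs we sum over ordered pairs of distinct vertices. Up to normalization, this is the Harary index of chemistry and the global efficiency of network analysis. The \DEF{harmonic centrality} of $u$ is $\sum_{v\ne u}1/d_G(u,v)$, and the \DEF{Wiener index} is the sum of the distances themselves.

\paragraph{Our contribution.}
We obtain the following results, where $\tO$ suppresses factors polylogarithmic in $n$.
\begin{itemize}
\item In planar graphs, directed or not, the inverse geodesic length, all harmonic centralities and the Wiener index can be computed deterministically in $\tO(n^{3/2})$ time (Corollary~\ref{cor:planar}).
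\item The same holds for undirected graphs of bounded orientable genus (Theorem~\ref{thm:genus}).
\item An $\tO(n^\alpha)$ algorithm for the inverse geodesic length or the Wiener index of planar graphs solves Exact Triangle on $N$ vertices and $5$-SUM on $N$ numbers in $\tO(N^{2\alpha})$ time (Theorem~\ref{thm:hard}). Hence $\alpha\ge5/4$ unless the $k$-SUM hypothesis fails for $k=10$.
\end{itemize}

The algorithms construct one combinatorial object. A \DEF{hub partition} of $G$ is a family of triples $(A,s,B)$, with $s\in V$ and nonempty $A,B\subseteq V$, such that the products $A\times B$ partition the ordered pairs of distinct vertices at finite distance, and
\[
  d_G(a,v)=d_G(a,s)+d_G(s,v)\qquad\text{for all }(a,v)\in A\times B .
\]
The distances $d_G(a,s)$ and $d_G(s,v)$ are stored with the triple. The \DEF{size} of the partition is $\sum(|A|+|B|)$. We build hub partitions of size $O(n^{3/2}\log^5n)$, and show that some planar graphs require size $\Omega(n^{3/2})$.

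The new idea is to use Voronoi diagrams on both sides of a separator at once. Suppose we want to know whether a given way of crossing the separator is the best one from $a$ to $v$. The Voronoi diagram of the source $a$ names a single rival that decides this question, and the Voronoi diagram of the target $v$ names another. We show that, if $t$ is any separator vertex between the two rivals, the answer is a threshold test on a quantity that depends on $v$ and $t$ but not on $a$ (Lemma~\ref{lem:key}). A logarithmic number of choices of $t$ per rival suffices, and the problem reduces to sorting.

\paragraph{Comparison to related work.}
Cabello~\cite{C22} computed the inverse geodesic length of planar graphs in $\tO(n^{9/5})$ time, and we know of no later improvement. We keep his idea of evaluating rational functions in batches. For the diameter and the Wiener index, his Voronoi diagram method~\cite{C19} was sped up to $\tO(n^{5/3})$ by Gawrychowski et al.~\cite{GKMSW}. Zheng and Prigan~\cite{ZP} recently reached $\tO(n^{3/2})$ for the diameter. Their envelope data structure finds maxima but not sums, and they list the Wiener index as an open problem. For bounded genus, Kluk et al.~\cite{KPPS} compute the diameter of unweighted graphs in $O(n^{2-1/25})$ time.

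Several of our ingredients are known. Zheng and Prigan, building on~\cite{GKMSW,LP}, use the wedges of Theorem~\ref{thm:vd}, the pseudoline property of Lemma~\ref{lem:pseudo}, and a recursion that stops at size $\sqrt n$. Voronoi diagrams were constructed after near-linear preprocessing by Boneh et al.~\cite{BGMPW} and, for directed graphs, by Mozes and Prigan~\cite{MP}. Point location and the resulting distance oracle come from~\cite{GMWW}. Section~\ref{sec:vd} proves these facts in the form we need, following the outline of those works.

The hypotheses for Exact Triangle and for $k$-SUM with odd $k$ were recently refuted~\cite{AV,CIMY}; the bound in~\cite{AV} for Exact Triangle is $O(N^{2.9983})$. Thus our reduction does not show that the exponent $3/2$ is optimal among all algorithms. It does show that any saving in the exponent is passed on, doubled, to both problems. To our knowledge, the $k$-SUM hypothesis stands for even $k$.

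\paragraph{Computation model.}
Hub partitions are computed using only additions, subtractions and comparisons of lengths. For exact sums of reciprocals we adopt the model of~\cite{C22}: ring operations have unit cost, and fractions are kept as pairs. For polynomially bounded integer lengths, the same time bounds hold on the word RAM with additive error $n^{-c}$, for any constant $c$. The reduction already applies to this approximate problem.

\paragraph{Roadmap.}
Section~\ref{sec:prelim} reduces the sums to hub partitions. Section~\ref{sec:planar} treats planar graphs, with the main argument in Section~\ref{sec:across}. Section~\ref{sec:genus} treats bounded genus, and Section~\ref{sec:lower} contains the lower bounds.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$. A \DEF{dyadic interval} is a set of integers of the form $[j2^k,(j+1)2^k)$. The next lemma is the usual segment tree decomposition.

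\begin{lemma}\label{lem:dyadic}
Suppose that each element of $X$ has an interval and each element of $Y$ has a point, all in an integer range of size $O(n)$. In $\tO(|X|+|Y|)$ time we can partition the pairs $(x,y)$ whose point lies in the interval into products $X_K\times Y_K$, indexed by dyadic intervals $K$. Each element occurs in $O(\log n)$ products. The intervals of $X_K$ contain $K$, and the points of $Y_K$ lie in $K$.
\end{lemma}
\begin{proof}
Split each interval into $O(\log n)$ dyadic intervals. Assign each point to the $O(\log n)$ dyadic intervals containing it, and group by sorting.
\end{proof}

\subsection{Algebraic computations}

\begin{lemma}[Aronov and Katz~\cite{AK}; see {\cite[Lemma 1]{C22}}]\label{lem:eval}
A sum of $m$ rational functions of constant degree can be evaluated at $k$ given points, none of them a pole of a summand, with $O((m+k)\log^2m\log\log m)$ ring operations.
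\end{lemma}

\begin{lemma}\label{lem:sums}
From a hub partition of size $m$ we can compute all harmonic centralities, $\IGL(G)$ and the Wiener index in $\tO(n+m)$ time. For polynomially bounded integer lengths, this also holds on the word RAM with additive error $n^{-c}$.
\end{lemma}
\begin{proof}
For each triple $(A,s,B)$, use Lemma~\ref{lem:eval} to evaluate $\sum_{v\in B}1/(x+d_G(s,v))$ at the points $x=d_G(a,s)$, $a\in A$. The values obtained for $a$ add up to its harmonic centrality. The contribution of the triple to the sum of distances is $|B|\sum_{a\in A}d_G(a,s)+|A|\sum_{v\in B}d_G(s,v)$. In undirected graphs we halve the totals.

On the word RAM, classify the numbers $x=d_G(a,s)$ and $y=d_G(s,v)$ by bit length, with a separate class for zero. For each of the $O(\log^2n)$ pairs of classes, all sums $z=x+y$ lie in some interval $[h,2h]$ with integer $h\ge1$. Replace $1/z$ by the first $O(\log n)$ terms of $\frac1{2h}\sum_{k\ge0}(1-\frac z{2h})^k$, which gives any desired inverse polynomial error. For each $x$, the sum of this polynomial over the class of $y$ is obtained from the first $O(\log n)$ power sums of that class, using integers with $O(\log^2n)$ bits. We round each result to $O(\log n)$ bits.
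\end{proof}

\section{Planar graphs}\label{sec:planar}

We first collect tools for plane graphs and their Voronoi diagrams. We then handle the pairs on opposite sides of a separator, and finish with a recursion.

\subsection{Preliminaries on planar graphs}

In this section every edge consists of two opposite \DEF{arcs}, each with its own nonnegative length. Parallel edges are allowed, but loops are not. A new arc is \DEF{long} if its length exceeds every finite distance in the graph to which it is added. Using long arcs, we can supply missing reverse arcs and triangulate a planar graph without changing finite distances. The two \DEF{sides} of a simple cycle $C$ are the subgraphs drawn in its closed interior and in its closed exterior.

\begin{lemma}[Miller~\cite{M}]\label{lem:miller}
Given a plane triangulation with $n$ vertices and a set $U$ of at least two vertices, we can find in $O(n)$ time a simple cycle of $O(\sqrt n)$ vertices with at most $2|U|/3$ vertices of $U$ strictly on either side.
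\end{lemma}

Let $T$ be a rooted spanning tree of a plane graph. The \DEF{tour} of $T$ lists all arcs of the graph during a depth-first traversal of $T$. At each vertex we scan the outgoing arcs clockwise, starting after the arc to the parent, and we descend as soon as an arc to a child is listed. At a root on the outer face, the scan starts at that face. The \DEF{position} of a non-root vertex $v$ is the position of the arc from its parent. The arcs with tails in the subtree of $v$ form a block immediately after this position. The edges outside $T$ define a spanning tree $T^*$ of the dual graph, which we root at the outer face.

\begin{lemma}[Klein~\cite{K}]\label{lem:mssp}
A connected plane graph with $O(n)$ edges and outer cycle $s_1\dots s_b$ can be preprocessed in $\tO(n)$ time to represent a shortest path tree $T_i$ from each $s_i$. The following are then available in $\tO(1)$ time: the distance from $s_i$ to a vertex; and, in both $T_i$ and $T_i^*$, the depth of a node, the $k$-th edge on its root path, the position of an arc in the tour, and the arc at a given position.
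\end{lemma}

Indeed, Klein's algorithm passes through $T_1,\dots,T_b$ with $\tO(n)$ edge exchanges in total. We keep the two trees in top trees~\cite{AHLT} and their cyclic tours in balanced search trees, where an exchange costs $O(1)$ splits and joins. Recording the history of each memory cell gives access to every version with logarithmic overhead.

We also use Sperner's lemma in its parity form. If the vertices of a triangulated disk are colored with three colors, the number of trichromatic triangles has the same parity as the number of boundary edges joining two prescribed colors.

\subsection{Voronoi diagrams in plane graphs}\label{sec:vd}

Let $H$ be a connected plane graph with $O(n)$ edges. Let $s_1,\dots,s_b$ be vertices in clockwise order along its outer face, where $3\le b=O(n)$ and repetitions are allowed. We call them \DEF{sites} and refer to them by their indices. Each site receives a weight $w(i)\ge0$, below a bound known in advance. The weights carry distinct infinitesimal parts to break ties. Site $j$ \DEF{beats} site $i$ at $v$ if
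\[
  w(j)+d_H(s_j,v)~<~w(i)+d_H(s_i,v).
\]
In the \DEF{Voronoi diagram} of $R\subseteq[b]$, the \DEF{owner} of $v$ is the site of $R$ that beats all others at $v$. The \DEF{cell} of a site is the set of vertices it owns. By the triangle inequality,
\begin{equation}\label{eq:down}
  \text{if $j$ beats $i$ at $z$, then $j$ beats $i$ at every descendant of $z$ in $T_i$.}
\end{equation}

We normalize $H$ once. Let $\Lambda$ exceed the sum of the weight bound and all arc lengths. Surround $H$ by a new cycle $s'_1\dots s'_b$, add the edges $s'_is_i$, and triangulate each inner face from a new vertex. The arcs $s'_i\to s_i$ get length $0$, the arcs $s'_i\to s'_{i+1}$ get length $\Lambda$, and all other new arcs get length $b\Lambda$. From now on $s_i$ denotes $s'_i$. Distances from sites to original vertices are unchanged, and $d_H(s_i,s_k)=((k-i)\bmod b)\Lambda$.

It follows that $T_i$ contains all but one edge of the outer cycle, so each node of $T_i^*$ has at most two children. Moreover, the cell of $i\in R$ meets the outer cycle in the interval from $s_i$ up to, but excluding, the next site of $R$. By~\eqref{eq:down}, this cell is a subtree of $T_i$ containing the root.

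Let $D(R)$ be the graph on $R$ in which two sites are adjacent if an edge of $H$ joins their cells. Cells can only grow when sites are removed. This gives \DEF{heredity}: an edge of $D(R)$ with both ends in $R'\subseteq R$ is an edge of $D(R')$. An \DEF{exit} of $i$ is an arc with its tail in the cell of $i$ and its head outside. Its \DEF{label} is the owner of the head.

\begin{lemma}\label{lem:structure}
Let $|R|\ge3$, and regard $R$ as a convex polygon.
\begin{itemize}
\item[(a)] $D(R)$ is a triangulation of this polygon.
\item[(b)] Along the tour of $T_i$, the labels of the exits of $i$ are sorted in clockwise order starting from $i$.
\end{itemize}
\end{lemma}
\begin{proof}
Consecutive sites of $R$ have cells that are adjacent on the outer cycle. Crossing chords $ij$ and $kl$ would give disjoint paths from $s_i$ to $s_j$ and from $s_k$ to $s_l$, which is impossible in a disk. Now suppose that $ij\notin D(R)$. Color each vertex according to whether its owner is $i$, is strictly between $i$ and $j$ in clockwise order, or is neither. Sperner's lemma gives a face with owners $i,k,l$ in these three classes. We have $l\ne j$, so the edge $kl$ crosses $ij$. Thus $D(R)$ is maximal, proving (a).

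For (b), take two exits with different labels $j$ and $k$. Join their tails to $s_i$ in $T_i$, and join their heads to $s_j$ and $s_k$ inside the respective cells. The result is a tree drawn in a disk and attached to the boundary at $s_i,s_j,s_k$. A clockwise walk around this tree from $s_i$ meets the two exits in tour order, and it meets the attachments in their boundary order.
\end{proof}

For sites $i,j,k$ in clockwise order, let $e(i,j,k)$ be the first exit of $i$ with label $k$ in the diagram of $\{i,j,k\}$.

\begin{lemma}\label{lem:three}
After the preprocessing of Lemma~\ref{lem:mssp}, for any weights we can compute $e(i,j,k)$, and also $D(R)$ when $|R|=4$, in $\tO(1)$ time.
\end{lemma}
\begin{proof}
By Sperner's lemma, the diagram of $\{i,j,k\}$ has a trichromatic inner face $f$. The two arcs of $f$ leaving the cell of $i$ are consecutive among the exits of $i$ in the tour. By Lemma~\ref{lem:structure}(b), they are the last exit with label $j$ and the first with label $k$. So $f$ is unique and determines $e(i,j,k)$.

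Consider the subtree of $T_i^*$ below the dual of an edge $uv\notin T_i$. It consists of the faces enclosed by the fundamental cycle of $uv$. It therefore contains $f$ exactly when an odd number of edges of this cycle join the cells of $i$ and $j$. Each of the paths in $T_i$ to $u$ and to $v$ has at most one edge with exactly one end in the cell of $i$, and binary search finds it. These two edges and $uv$ determine the parity, since an edge common to both paths is counted twice. Hence we can test in $\tO(1)$ time whether a given subtree of $T_i^*$ contains $f$.

We find $f$ by binary search on the tour of $T_i^*$. Let $x$ be the tail of the middle arc. A binary search on the root path of $x$ finds the lowest ancestor $y$ whose subtree contains $f$. Testing the children of $y$ either shows that $f=y$, or gives a subtree containing $f$ but not $x$. The block of that subtree lies on one side of the middle arc, and we continue on that side.

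Now let $|R|=4$. Give two consecutive sites the same color. Sperner's lemma shows that some inner face has three different owners, and it must be the trichromatic face of that triple. We compute the faces of all four triples and select one that has three different owners in the diagram of $R$. Two of those owners form the diagonal of $D(R)$.
\end{proof}

\begin{lemma}\label{lem:delaunay}
After the same preprocessing, $D([b])$ can be computed in $\tO(b)$ time for any weights.
\end{lemma}
\begin{proof}
By divide and conquer, it suffices to obtain $D(R)$ in $\tO(|R|)$ time from $D(R_1)$ and $D(R_2)$, where $R$ is an interval of indices with lower half $R_1$ and upper half $R_2$. Call an edge of $D(R)$ \emph{mixed} if it joins the halves. By heredity and maximality, the other edges of $D(R)$ are precisely the edges of $D(R_1)$ and $D(R_2)$ that cross no mixed edge. They are recognized by having no endpoint of a mixed edge strictly between their ends.

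We list the mixed edges, starting with the one from $\min R$ to $\max R$. A mixed edge $ij$ with $j\ge i+2$ lies on a triangle $ikj$ with $i<k<j$, and this triangle contains the next mixed edge. It remains to find $k$ in $\tO(1)$ time.

Suppose that $k\in R_1$. Then $k$ is among the neighbors $k_1<\dots<k_m$ of $i$ in $D(R_1)$ that are larger than $i$. We claim that, for $c<m$,
\[
  ik_{c+1}\in D(\{i,k_c,k_{c+1},j\})\iff k_{c+1}\le k .
\]
Let $k_{c+1}\le k$. An edge of $D(R)$ crossing $ik_{c+1}$ cannot cross $ik$, so it would have both ends in $R_1$ and would cross $ik_{c+1}$ in $D(R_1)$. Hence $ik_{c+1}\in D(R)$, and heredity gives the left side.

Conversely, suppose that the left side holds and $k\le k_c$. Put $R'=\{i,k,k_c,k_{c+1},j\}$. By heredity, $D(R')$ contains $kj$ but not $k_cj$. Thus $k<k_c$, and the quadrilateral $k\,k_c\,k_{c+1}\,j$ has the diagonal $kk_{c+1}$ in $D(R')$. Then $D(\{i,k,k_c,k_{c+1}\})$ contains the crossing edges $kk_{c+1}$ and $ik_c$, a contradiction.

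By the claim and Lemma~\ref{lem:three}, a binary search returns a candidate $k'\in R_1$ that equals $k$ whenever $k\in R_1$. Symmetrically, we get a candidate $k''\in R_2$. If both exist, the diagonal of $D(\{i,k',k'',j\})$ decides between them: it is $k'j$ if $k=k'$, and $ik''$ if $k=k''$.
\end{proof}

Let $\pos_i(v)$ be the position of $v$ in the tour of $T_i$. It does not depend on the weights.

\begin{theorem}\label{thm:vd}
After $\tO(n)$ preprocessing, the following can be computed in $\tO(b)$ time for the diagram of $[b]$ with any given weights.
\begin{itemize}
\item[(a)] For each $i$, a partition of the positions into intervals, called \DEF{wedges}, each with a \DEF{guard} $j\ne i$. If $\pos_i(v)$ lies in the wedge, then $i$ owns $v$ if and only if $i$ beats $j$ at $v$. There are fewer than $4b$ wedges in total.
\item[(b)] A data structure that returns the owner of a vertex in $\tO(1)$ time.
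\end{itemize}
\end{theorem}
\begin{proof}
Compute $D=D([b])$, which has $2b-3$ edges. Let $j_1,\dots,j_m$ be the neighbors of $i$ in clockwise order. For $0<c<m$, let $e_c$ be the position of $e(i,j_c,j_{c+1})$, and put $e_0=-\infty$ and $e_m=\infty$. An exit with label $j_c$ remains such an exit in every subdiagram containing $i$ and $j_c$, so its position lies in $[e_{c-1},e_c)$. In particular, the $e_c$ increase. We take $[e_{c-1},e_c)$ as a wedge with guard $j_c$.

If $i$ owns $v$, it beats every guard at $v$. Otherwise, let $e$ be the exit on the path to $v$ in $T_i$, and let $j_c$ be its label. By~\eqref{eq:down}, $j_c$ beats $i$ throughout the subtree below $e$, and in particular at $v$. The arcs after $e$ and up to position $\pos_i(v)$ have their tails in this subtree, so none of them is $e(i,j_c,j_{c+1})$. Hence $\pos_i(v)\in[e_{c-1},e_c)$, which proves (a).

For (b), split $D$ recursively along balanced diagonals, to depth $O(\log b)$. Consider a query $v$ and a diagonal $ij$, where $i$ beats $j$ at $v$. Let $k$ be the guard of the wedge of $i$ containing $\pos_i(v)$. If $i$ beats $k$, then $i$ is the owner. Otherwise, following guards from $k$ traces a path in $D$ to the owner, on which each site beats its predecessor. This path avoids $i$ and $j$, so the owner is on the same side of $ij$ as $k$. We continue on that side until a single triangle remains.
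\end{proof}

\begin{corollary}\label{cor:oracle}
A planar graph can be preprocessed in $\tO(n^{3/2})$ time to answer distance queries in $\tO(1)$ time.
\end{corollary}
\begin{proof}
Triangulate, take the cycle $C$ of Lemma~\ref{lem:miller} for $U=V$, and compute all distances to vertices of $C$ by Dijkstra's algorithm. For each vertex $u$ and each side of $C$, build the structure of Theorem~\ref{thm:vd}(b) with sites $s\in C$ and weights $d_G(u,s)$. Locating $v$ in its side gives the minimum length of a walk from $u$ to $v$ that meets $C$. Recurse on the subgraphs strictly inside and strictly outside $C$. A query takes the minimum over $O(\log n)$ levels.
\end{proof}

\begin{lemma}\label{lem:pseudo}
Fix a site $q$, and define $\kappa_t(v)=d_H(s_t,v)-d_H(s_q,v)$. For any vertices $v,v'$, the set $\{t:\kappa_t(v')<\kappa_t(v)\}$ is an interval in the linear order $q,q+1,\dots,b,1,\dots,q-1$.
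\end{lemma}
\begin{proof}
Put $\Delta(z)=d_H(z,v')-d_H(z,v)$ and $Z=\{z:\Delta(z)<\Delta(s_q)\}$. The set in question is $\{t:s_t\in Z\}$. By the triangle inequality, $\Delta$ does not increase along a shortest path to $v'$, and does not decrease along a shortest path to $v$. Thus both $Z$ and its complement induce connected subgraphs. If $t_1,t_2,t_3$ come in this order, with $s_{t_1},s_{t_3}\in Z$ and $s_{t_2}\notin Z$, we get disjoint paths from $s_{t_1}$ to $s_{t_3}$ and from $s_q$ to $s_{t_2}$. This contradicts planarity.
\end{proof}

\subsection{Across a separation}\label{sec:across}

Let $H_1$ and $H_2$ be graphs as in Section~\ref{sec:vd}, with sites $r_1,\dots,r_b$ and $s_1,\dots,s_b$. Diagrams and positions in $H_1$ are always taken with the arcs reversed. Fix $A\subseteq V(H_1)$, $B\subseteq V(H_2)$, and an arbitrary nonnegative $b\times b$ matrix $M$. Put $m=|A|+|B|$.

A \DEF{route} is a pair $\sigma=(p,q)\in[b]^2$, and $q$ is its \DEF{column}. Its cost for $(a,v)\in A\times B$ is
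\[
  F_{av}(p,q)~=~d_{H_1}(a,r_p)+M(p,q)+d_{H_2}(s_q,v).
\]
To break ties we add $(pb+q)\varepsilon$ to $M(p,q)$, with $\varepsilon$ infinitesimal. The cheapest route \DEF{wins} the pair $(a,v)$.

A \DEF{source record} of $\sigma=(p,q)$ is a triple $(a,J,\tau)$, consisting of a vertex $a\in A$, an interval $J$, and a route $\tau\ne\sigma$ called the \DEF{rival}, such that
\begin{equation}\label{eq:test}
  \sigma\text{ wins }(a,v)\iff F_{av}(\sigma)<F_{av}(\tau)
\end{equation}
for all $v\in B$ with $\pos_q(v)\in J$. Symmetrically, a \DEF{target record} of $\sigma$ is a triple $(v,I,\tau)$ such that~\eqref{eq:test} holds for all $a\in A$ with $\pos_p(a)\in I$. Records $(a,J,\tau)$ and $(v,I,\tau')$ of $\sigma$ \DEF{match} if $\pos_q(v)\in J$ and $\pos_p(a)\in I$.

\begin{lemma}\label{lem:records}
In $\tO(n+b^2+mb)$ time we can compute $O(mb)$ records with the following property. For each $(a,v)\in A\times B$, the winning route has exactly one matching pair formed by a source record for $a$ and a target record for $v$.
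\end{lemma}
\begin{proof}
Let $w_a(q)=\min_p\{d_{H_1}(a,r_p)+M(p,q)\}$, and let $p_a(q)$ attain this minimum. Then $p_a(q)$ is the owner of $a$ in the diagram of $H_1$ with weights $M(\cdot,q)$. So Theorem~\ref{thm:vd}(b) provides all these values in $\tO(n+b^2+|A|b)$ time.

A route $(p,q)$ wins $(a,v)$ exactly when $p=p_a(q)$ and $q$ owns $v$ in the diagram of $H_2$ with weights $w_a$. For each $a$, apply Theorem~\ref{thm:vd}(a) to these weights. A wedge $J$ of $q$ with guard $q'$ gives the source record $(a,J,(p_a(q'),q'))$ of the route $(p_a(q),q)$. This makes fewer than $4b$ records for $a$.

Target records are obtained by exchanging the roles of the two graphs. The stated property holds because the wedges of a site partition the positions.
\end{proof}

The next lemma is the core of the algorithm. In it, $\kappa_t$ and the order of the columns are those of Lemma~\ref{lem:pseudo} for the graph $H_2$ and the site $q$.

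\begin{lemma}\label{lem:key}
Let $(a,J,\tau)$ and $(v',I,\tau')$ be matching records of $\sigma=(p,q)$, and let $t$ lie weakly between the columns of $\tau$ and $\tau'$. If $\sigma$ wins a pair $(a,v)$ but does not win $(a,v')$, then $\kappa_t(v')<\kappa_t(v)$.
\end{lemma}
\begin{proof}
Let $\rho$ be either of the rivals $\tau,\tau'$, and let $c$ be its column. Since the records match and $\sigma$ does not win $(a,v')$, equivalence~\eqref{eq:test} gives $F_{av'}(\rho)<F_{av'}(\sigma)$. Since $\sigma$ wins $(a,v)$, we have $F_{av}(\sigma)<F_{av}(\rho)$. Therefore
\[
  \kappa_c(v')-\kappa_c(v)=\bigl(F_{av'}(\rho)-F_{av'}(\sigma)\bigr)-\bigl(F_{av}(\rho)-F_{av}(\sigma)\bigr)<0 ,
\]
where the terms involving $a$ and $M$, including the infinitesimals, cancel. So the desired inequality holds at the columns of both rivals. By Lemma~\ref{lem:pseudo}, it holds at $t$.
\end{proof}

\begin{theorem}\label{thm:across}
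In $\tO(n+b^2+mb)$ time we can partition $A\times B$ into products $A'\times B'$, each given with a route that wins all its pairs, such that $\sum(|A'|+|B'|)=O(mb\log^4n)$.
\end{theorem}
\begin{proof}
Compute the records of Lemma~\ref{lem:records}, and treat each route $\sigma=(p,q)$ separately. Matching consists of two conditions of the form ``a point lies in an interval''. Two nested applications of Lemma~\ref{lem:dyadic} therefore partition the matching pairs of records into products.

We refine each product by the columns of the rivals. Number the columns $0,\dots,b-1$, starting at $q$. Write $c$ for the column of the rival in a source record, and $c'$ for that in a target record. Apply Lemma~\ref{lem:dyadic} to the condition $c'\in[c,b-1]$, and give the product indexed by $K$ the column $t=\min K$. Apply it also to the condition $c'\in[0,c-1]$, now taking $t=\max K$. The matching pairs are now partitioned into products $\mathcal A\times\mathcal B$, each with a single column $t$ that lies weakly between $c$ and $c'$ for all its pairs. Each record occurs in $O(\log^3n)$ products.

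In each product, sort $\mathcal B$ by decreasing $\kappa_t$. By Lemma~\ref{lem:key}, for each record $(a,J,\tau)\in\mathcal A$, the targets $v$ such that $\sigma$ wins $(a,v)$ form a prefix of this list. We find the prefix by binary search, using the test~\eqref{eq:test}. A last application of Lemma~\ref{lem:dyadic}, to these prefixes, partitions the pairs won by $\sigma$ into products.

Each record occurs in $O(\log^4n)$ final products and accounts for $\tO(1)$ time. By Lemma~\ref{lem:records}, each pair of $A\times B$ is covered exactly once.
\end{proof}

\subsection{Final algorithm}

\begin{theorem}\label{thm:planar}
Every directed planar graph $G$ with $n$ vertices and positive lengths has a hub partition of size $O(n^{3/2}\log^5n)$, which can be computed deterministically in $\tO(n^{3/2})$ time.
\end{theorem}
\begin{proof}
Triangulate $G$ with long arcs and build the oracle of Corollary~\ref{cor:oracle}. We describe a recursive procedure that covers the ordered pairs of distinct vertices in a set $U$, initially $V$. Only $U$ shrinks in the recursion; the graph remains $G$.

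If $|U|\le\sqrt n$, output $(\{a\},a,U\setminus\{a\})$ for each $a\in U$. Otherwise, take the cycle $C$ of Lemma~\ref{lem:miller}, and let $A$ and $B$ be the parts of $U$ strictly inside and strictly outside $C$. For each $s\in U\cap C$, output $(\{s\},s,U\setminus\{s\})$ and $(A\cup B,s,\{s\})$.

Let $H_1$ and $H_2$ be the sides of $C$ containing $A$ and $B$. In each of them, regard $C$ as the outer cycle and its vertices as the sites. Use the oracle to set $M(p,q)=d_G(r_p,s_q)$. Every cost $F_{av}(p,q)$ is the length of a walk from $a$ to $v$ through $s_q$. Splitting a shortest path at its first and last vertices on $C$ shows that the minimum cost is $d_G(a,v)$. Thus each product $A'\times B'$ of Theorem~\ref{thm:across}, with route $(p,q)$, gives a valid triple $(A',s_q,B')$. We treat $B\times A$ in the same way, and then recurse on $A$ and on $B$. The oracle supplies the distances stored with the triples.

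A call with $|U|>\sqrt n$ takes $\tO(n+|U|\sqrt n)=\tO(|U|\sqrt n)$ time, and its output has size $O(|U|\sqrt n\log^4n)$. The same bounds hold in the base case. The recursion has depth $O(\log n)$, and the sets at any one depth are disjoint. This gives the claimed totals.

Finally, in each triple $(A,s,B)$, delete the vertices $a\in A$ and $v\in B$ whose stored distance is at least the length of a long arc, and discard empty products. This removes exactly the pairs that were unreachable in the input.
\end{proof}

Combining this with Lemma~\ref{lem:sums} gives our main result.

\begin{corollary}\label{cor:planar}
For a directed or undirected planar graph with $n$ vertices and positive lengths, the inverse geodesic length, all harmonic centralities and the Wiener index can be computed deterministically in $\tO(n^{3/2})$ time.
\end{corollary}

\section{Bounded genus}\label{sec:genus}

Graphs in this section are undirected. Theorem~\ref{thm:across} assumes nothing about $M$, so the two cyclic orders of sites need not be related. We exploit this by moving sites from several faces to a single one, independently in $H_1$ and $H_2$.

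\subsection{Sites on several faces}

We use a finite portion of a universal cover, a standard tool for graphs on surfaces.

\begin{lemma}\label{lem:unfold}
Let $H$ be a connected plane graph with $O(n)$ edges, and let $S$ be a set of vertices covered by $h=O(1)$ marked faces. In $\tO(n)$ time we can construct a connected plane graph $\hat H$ with $O(n)$ edges, a copy $\hat v$ of each $v\in V(H)$, and $O(|S|)$ sites on the outer face, each a copy of a vertex of $S$. For $s\in S$, the distance $d_H(s,v)$ is the minimum of $d_{\hat H}(s',\hat v)$ over the sites $s'$ that are copies of $s$.
\end{lemma}
\begin{proof}
Assume $h\ge2$, and attach a pendant vertex inside each marked face. In a shortest path tree from one pendant vertex, let $T$ be the union of the paths to the others. Its vertices of degree at least three split $T$ into fewer than $2h$ \emph{branches}, each a shortest path. Cutting the sphere along $T$ gives a graph $H'$ in a disk, whose boundary consists of two copies of each branch. Call these copies, without the pendant vertices, the \emph{banks} of the branch.

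Join corresponding vertices on the two banks of each branch by \emph{rungs} of length zero. The resulting graph has the same distances as $H$. Between any two of its vertices, take a shortest path with the fewest rungs. If it used three rungs of one branch, it would visit a fixed bank both before and after the second of them. Following that bank instead would save a rung without increasing the length. So the path has at most $4h$ rungs.

To build $\hat H$, start with a central copy of $H'$, in which we choose the vertices $\hat v$. At each bank, attach a new copy of $H'$ by rungs to its opposite bank. Repeat at the unused banks of the new copies, for $4h$ generations. This uses $O(1)$ disks, attached along their boundaries in a tree pattern, so the result is plane. All copies of pendant edges lie on its outer face. Delete one such edge from each copy of each marked face. This merges those faces with the outer face and keeps the graph connected. In each copy of $H'$, take as a site the copy of each $s\in S$ at a fixed corner of a marked face.

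Every walk in $\hat H$ projects to a walk of the same length in $H$. Conversely, every path from $v$ with at most $4h$ rungs lifts to a path from $\hat v$. The distance formula follows.
\end{proof}

\subsection{Final algorithm}

A triangulation of an orientable surface of positive genus with $n$ vertices has a noncontractible cycle with $O(\sqrt n)$ edges~\cite{AH}. In genus $g$, a noncontractible cycle with at most $k$ edges can be found in $O(gnk)$ time if one exists~\cite{CCL}.

\begin{theorem}\label{thm:genus}
The bounds of Theorem~\ref{thm:planar} and Corollary~\ref{cor:planar} hold for undirected graphs given with an embedding in an orientable surface of fixed genus $g$.
\end{theorem}
\begin{proof}
By treating components separately and adding $O(n)$ vertices and long edges, we may assume that $G$ is a triangulation. The added vertices are removed from the sets of the triples at the end.

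While some component is not a sphere, cut it along a noncontractible cycle with $O(\sqrt n)$ edges. Close each of the two holes with a new vertex, joined to the boundary by long edges. After at most $2g$ cuts we have a union $G_0$ of plane triangulations. Call the new vertices and their later copies \emph{centers}, and call all other copies of duplicated vertices \emph{ports}. There are $O(1)$ centers and $O(\sqrt n)$ ports, and each port is adjacent to a center. Walks in $G_0$ that avoid centers project to $G$, and paths in $G$ without duplicated interior vertices lift to $G_0$.

Let $H$ be a component of $G_0$, or a side of a cycle $C$ in a component. Let $S$ consist of the ports in $H$ and, in the second case, the vertices of $C$ other than centers. Delete edges incident to centers for as long as $H$ stays connected. The remaining edges at centers are bridges, so each center lies on just one face, and that face is incident to all its former neighbors in $H$. Hence $S$ is covered by $O(1)$ faces, and Lemma~\ref{lem:unfold} applies. We call the resulting graph the \emph{unfolding} of $H$.

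Run Dijkstra's algorithm in $G$ from every duplicated vertex. Cover the pairs that contain such a vertex by using it as the hub, with total size $O(n^{3/2})$. For the remaining pairs,
\[
  d_G(u,v)=\min\Bigl\{d_{G_0}(u,v),\ \min_{s\text{ port}}\bigl(d_G(u,s)+d_{G_0}(s,v)\bigr)\Bigr\}.
\]
Corollary~\ref{cor:oracle} handles the first term. For the second, build for each $u$ the structure of Theorem~\ref{thm:vd}(b) in the unfolding of each component, with weights $d_G(u,s)$. Deleting edges at centers does not affect the overall minimum. This gives a distance oracle for $G$ with the bounds of Corollary~\ref{cor:oracle}.

For pairs in different components of $G_0$, apply Theorem~\ref{thm:across} to the unfoldings of the two components. Within a component, run the recursion of Theorem~\ref{thm:planar} on its non-duplicated vertices of $G$, using the unfoldings of the two sides of $C$. In both cases there are $O(\sqrt n)$ sites, and we repeat sites to make their numbers equal. The matrix $M$ holds the distances in $G$ between the originals of the sites.

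Split a shortest path in $G$ at its first and last vertices that are duplicated or lie on $C$. Its initial and final parts lift to the two unfoldings, so the cheapest route has cost $d_G(a,v)$, and it projects to a shortest path. The analysis of Theorem~\ref{thm:planar} now applies unchanged.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Both bounds use a weighted grid of the kind introduced by Gavoille et al.~\cite{GPPR} for distance labels and adapted by Abboud and Dahlgaard~\cite{AD} for dynamic problems.

Fix positive integers $N,K$, and put $P=2(N+1)^2K$. For an $N\times N$ matrix $c$ with entries in $[0,K/2]$, let $\Gamma(c)$ be the following undirected plane graph. Its vertices are the pairs $(i,l)\in\{0,\dots,N\}^2$, where $i$ is the row and $l$ is the column. Vertical edges have length $P$, and horizontal edges in row $i$ have length $P-iK$. For $i,l\in[N]$, a diagonal from $(i,l-1)$ to $(i-1,l)$ has length $2P-iK-c_{il}$.

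\begin{lemma}\label{lem:grid}
For $i,l\in[N]$, the distance from $(i,0)$ to $(0,l)$ in $\Gamma(c)$ is $(i+l)P-ilK-c_{il}$. If the diagonals are removed, then for $i>k$ and $j<l$ the unique shortest path from $(i,j)$ to $(k,l)$ follows row $i$ and then column $l$.
\end{lemma}
\begin{proof}
Count a diagonal as two steps, so that each step has length between $P-(N+1)K$ and $P$. A path that ever increases its row or decreases its column makes at least two extra steps. By the choice of $P$, it is not shortest.

The remaining paths have the same number of steps. Compared with length $P$ per step, entering a new column from row $r$ saves $rK$, plus an entry of $c$ if a diagonal is used. This proves the second claim. For the first, a path that enters every column from row $i$ can use a diagonal only for the last column, so its best saving is $ilK+c_{il}$. Any other path gains at most $K/2$ from a diagonal leaving row $i$, and loses at least $K/2$ on each column entered from a lower row. Its saving is therefore at most $ilK$.
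\end{proof}

\begin{theorem}
There are undirected planar graphs with polynomially bounded integer lengths in which every hub partition has size $\Omega(n^{3/2})$.
\end{theorem}
\begin{proof}
Take the grid without diagonals, with $K=1$, and consider the $\binom{N+1}2^2$ pairs in the second claim of Lemma~\ref{lem:grid}. If a triple $(A,s,B)$ covers such a pair $(a,v)$, then $a$ is in the row of $s$ or $v$ is in the column of $s$. So the triple covers at most $(N+1)(|A|+|B|)$ of these pairs, and the size is $\Omega(N^3)$.
\end{proof}

\DEF{Exact Triangle} asks whether three $N\times N$ matrices satisfy $X_{ji}+Y_{il}+Z_{lj}=0$ for some $i,j,l$. The problem \DEF{$k$-SUM} asks whether one can pick one number from each of $k$ lists of length $N$ so that the sum is zero. In both problems the inputs are integers of absolute value $N^{O(1)}$.

\begin{theorem}\label{thm:hard}
Let $\alpha\ge1$. Suppose that, for every constant $c$, the inverse geodesic length of undirected planar graphs with lengths in $[n^c]$ can be computed with additive error $n^{-c}$ in $\tO(n^\alpha)$ time. Then Exact Triangle and $5$-SUM can be solved in $\tO(N^{2\alpha})$ time, and $10$-SUM in $\tO(N^{4\alpha})$ time. The same holds with the Wiener index in place of the inverse geodesic length.
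\end{theorem}
\begin{proof}
We first solve an intermediate problem. We are given an $N\times N$ matrix $Y$ and lists $\mathcal X_1,\dots,\mathcal X_N$ and $\mathcal Z_1,\dots,\mathcal Z_N$, with at most $N^2$ entries in each family. All numbers are integers of absolute value at most $W=N^{O(1)}$. We want to count the zeros among the sums $x+Y_{il}+z$ with $i,l\in[N]$, $x\in\mathcal X_i$ and $z\in\mathcal Z_l$.

Put $K=4W$, $Q=10NP$ and $L=10N^4Q^2$. Let $\Gamma^+$ be the grid with $c_{il}=W-Y_{il}$, and let $\Gamma^-$ be the grid with $c_{il}=W$. Form $G$ from the two grids as follows.
\begin{itemize}
\item Join their corners $(0,0)$ by an edge of length $Q$.
\item For each $x\in\mathcal X_i$, add a vertex $a_x$. Join it to $(i,0)$ in $\Gamma^+$ with length $L+x$, and to $(i,0)$ in $\Gamma^-$ with length $L$.
\item For each $z\in\mathcal Z_l$, add a vertex $v_z$. Join it to $(0,l)$ in $\Gamma^+$ with length $L+z$, and to $(0,l)$ in $\Gamma^-$ with length $L$.
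\end{itemize}
Let $A$ and $B$ be the sets of vertices $a_x$ and $v_z$. The graph has $O(N^2)$ vertices, and drawing the grids as mirror images shows that it is planar.

Any two grid vertices are at distance less than $2Q$. So no shortest path has an interior vertex in $A\cup B$, and deleting such vertices changes no other distance. Consequently,
\[
  \Sigma~:=~\sum_{a\in A,\,v\in B}\frac1{d_G(a,v)}~=~\IGL(G)-\IGL(G-A)-\IGL(G-B)+\IGL(G-A-B).
\]
A path from $a_x$ to $v_z$ through the edge of length $Q$ is longer than the best path through $\Gamma^-$. Thus Lemma~\ref{lem:grid} gives $d_G(a_x,v_z)=2L+\delta_{xz}$, where
\[
  \delta_{xz}=(i+l)P-ilK-W+\min\{0,\,x+Y_{il}+z\}\in[0,Q].
\]
Moreover,
\[
  2L|A||B|-4L^2\Sigma~=~\sum_{x,z}\delta_{xz}-\sum_{x,z}\frac{\delta_{xz}^2}{2L+\delta_{xz}},
\]
and the last sum is at most $1/20$. Four values of $\IGL$, each with error at most $1/(100L^2)$, therefore determine the integer $\sum\delta_{xz}$. With the Wiener index, the same inclusion--exclusion gives this integer directly.

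Subtracting the known terms leaves $\Psi_0=\sum\min\{0,x+Y_{il}+z\}$. Repeating with every $x$ shifted by $1$ and by $-1$ gives $\Psi_1$ and $\Psi_{-1}$. The number of zero sums is $2\Psi_0-\Psi_1-\Psi_{-1}$. So the intermediate problem takes $\tO(N^{2\alpha})$ time.

For Exact Triangle with entries bounded by $W'$, take $\mathcal X_i=(X_{ji}+4W'j)_{j\in[N]}$ and $\mathcal Z_l=(Z_{lk}-4W'k)_{k\in[N]}$. A zero sum forces $j=k$, so zero sums correspond to zero triangles.

For $5$-SUM we adapt a reduction of Abboud and Lewi~\cite{AL}. Let the lists be $S_1,\dots,S_5$, without repetitions. Each nonzero difference in $S_3$ has $O(\log N)$ prime factors. By averaging, there is a prime $p$ with $N\le p=\tO(N)$ such that at least half of the elements of $S_3$ are alone in their residue class modulo $p$. Trying all candidates finds it in $\tO(N^2)$ time. For $i,l\in[p]$, let $\mathcal X_i$ hold the sums in $S_1+S_2$ congruent to $i$, and let $\mathcal Z_l$ hold the sums in $S_4+S_5$ congruent to $l$. Let $Y_{il}$ be an element of $S_3$ congruent to $-i-l$ if there is one, and any element of $S_3$ otherwise. Every zero sum is a solution, and every solution whose third element is alone in its class is detected. We remove those elements from $S_3$ and repeat, for $O(\log N)$ rounds.

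Finally, merging the lists in pairs turns $10$-SUM into $5$-SUM on lists of length $N^2$.
\end{proof}

In particular, if $10$-SUM requires $N^{5-o(1)}$ time, then both indices require $n^{5/4-o(1)}$ time in planar graphs.

\section{Conclusions}

A hub partition does not depend on the function being summed. By Lemma~\ref{lem:eval}, our time bound also holds for the sum of any rational function of constant degree of the distances. Sorting within each triple gives, in the same time, all eccentricities and the number of vertices within a prescribed distance of each vertex. The sums can be restricted to given sets of sources and targets by deleting the other vertices from the products.

We have determined the worst-case size of hub partitions of planar graphs up to logarithmic factors, but not the exponent of the inverse geodesic length itself. It is at most $3/2$ and, conditionally, at least $5/4$. Our lower bounds need weighted edges, so a near-linear algorithm remains possible for unit lengths. Lemma~\ref{lem:unfold} needs symmetric lengths, and the case of directed graphs of bounded genus is also left open.

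\end{document}
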